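\documentclass[11pt]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{problem}[lemma]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\bp}{\bar\psi}
\newcommand{\V}{\mathcal V}
\newcommand{\Cas}{\mathcal C}
\newcommand{\one}{\mathbf 1}

\title{Casimirs and the energy principle\\ in 2D magnetohydrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the energy principle of ideal magnetohydrodynamics implies nonlinear stability in two dimensions: a simple static equilibrium of an incompressible fluid with coercive second variation is Lyapunov stable in the energy norm. The equilibrium may have islands, X-points and neutral lines, and the proof uses Casimirs attached to the individual edges of its Reeb graph. We also show that, up to a logarithmic factor, a small resistivity $\eta$ cannot destroy such an equilibrium before the time $1/\eta$, and we state several open questions.
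\end{abstract}

\tableofcontents

\section{Introduction}

The energy principle of Bernstein, Frieman, Kruskal and Kulsrud \cite{BFKK} is the basic stability test of plasma physics. It says that a perfectly conducting fluid at rest is linearly stable exactly when the second variation $\delta W$ of its potential energy is non-negative on all fluid displacements, see also \cite{LMP}. In finite dimensions a positive second variation gives Lyapunov stability, by the Lagrange--Dirichlet theorem. For a continuum this step is not automatic, see \cite{BM} for elasticity and \cite{PS} for plasmas. Whether the energy principle implies \emph{nonlinear} stability has, to our knowledge, remained open even for incompressible fluids in two dimensions.

The available general results rest on Arnold's energy-Casimir method \cite{Arn}, adapted to magnetic fields in \cite{HMRW,VMI}. They need two extra hypotheses. The current must be a single-valued function of the magnetic flux, and $\delta W$ must be positive also on variations that no displacement produces. The first hypothesis can fail as soon as there are two magnetic islands. The second fails for the Harris sheet, the standard model of a reversing field. Results based on dispersion or damping, such as \cite{BSS,BFV}, concern fields without zeros.

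\medskip

Recall that a planar incompressible conducting fluid with velocity $u$ and magnetic field $B=\nabla^\perp\psi$ obeys the equations
\begin{equation}\label{mhd}
\partial_tu+u\cdot\nabla u=-\nabla\Pi-\Delta\psi\,\nabla\psi+\nu\Delta u,\qquad
\partial_t\psi+u\cdot\nabla\psi=\eta\Delta\psi,\qquad \operatorname{div}u=0,
\end{equation}
where $\nu\ge0$ is the viscosity and $\eta\ge0$ is the resistivity. For $\eta=0$ the flux function $\psi$ is transported by an area-preserving flow, so all integrals $\int F(\psi)$ are conserved. These are the Casimirs of the classical method.

Izosimov and Khesin \cite{IK}, building on \cite{IKM}, showed that such integrals are an incomplete set of invariants of a transported function. One has to integrate separately over each edge of its \emph{Reeb graph}, the space of connected components of its level sets. In this paper we use these finer Casimirs to remove both extra hypotheses.

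\begin{example}\label{ex:intro}
Let $\bp$ be the flux function of an equilibrium in a disk, with two maxima and one saddle. Its Reeb graph has the shape of the letter Y, and the two upper edges correspond to the two islands. The current $J=-\Delta\bp$ is a function on this graph, and it may take different values on the two islands at the same value of $\bp$. In that case $\bp$ is not a critical point of any functional $\int\frac12|\nabla\psi|^2-F(\psi)$. It becomes critical once $F$ is allowed to depend on the edge. The other edgewise Casimirs then confine the perturbation, to first order, to the variations on which the energy principle is tested.
\end{example}

We measure the distance to an equilibrium with field $\bar B=\nabla^\perp\bp$ by
$$d(t)^2=\|u(t)\|_{L^2}^2+\|B(t)-\bar B\|_{L^2}^2 .$$
An equilibrium is \emph{simple} if its magnetic nulls are nondegenerate points or circles, not lying on the wall or on a common level curve. It is \emph{strictly stable} if $\delta W\ge\gamma\|\delta B\|^2_{L^2}$ for some $\gamma>0$ and all displacements. See Definitions \ref{def:simple} and \ref{def:stable}.

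\medskip

{\bf Theorem A (= Theorem \ref{thm:ideal}).} {\it For every simple strictly stable equilibrium there is a constant $C$ such that each smooth solution of \eqref{mhd} with $\eta=0$, $\nu\ge0$ and small $d(0)$ satisfies $d(t)\le C\,d(0)$ on its whole interval of existence.}

\medskip

The initial perturbation need only be small in energy, and it may have a different magnetic topology. The hypothesis is sharp except for the marginal case, since a negative value of $\delta W$ gives linear instability.

With resistivity the field lines reconnect, and many ideally stable equilibria become unstable. Linear theory predicts that the tearing mode of a reversing field grows on the time scale $\eta^{-3/5}$ \cite{FKR}. Rutherford \cite{Ruth} argued that nonlinear effects slow it down to the diffusive scale $\eta^{-1}$, see also \cite{Wael}. The next theorem proves that, up to a logarithm, no solution starting sufficiently close can leave the equilibrium on a shorter scale.

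\medskip

{\bf Theorem B (= Corollary \ref{cor:res}).} {\it For every simple strictly stable equilibrium there are $c,C>0$ such that, for all small $\eta>0$ and all $\nu\ge0$, each finite-energy solution satisfies}
$$d(t)\le C\big(d(0)+\sqrt{\eta t}\,\big)\qquad\text{\it as long as}\qquad d(0)+\sqrt{\eta t}\le c\,|\log\eta|^{-5}.$$

Both theorems apply to every sheared field in a periodic channel that has simple zeros and does not vanish on the walls, see Example \ref{ex:shear}.

\begin{remark}
It is instructive to compare this with the Euler equation, for which the edgewise Casimirs were introduced. There the transported function is the vorticity. The energy does not control its gradient, so a thin filament can carry one branch of the Reeb graph into another at almost no cost. Here the energy is the Dirichlet integral of the transported function. A filament has positive capacity, and hence a definite cost, however thin it is. This is why the edgewise Casimirs can serve as Lyapunov functions.
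\end{remark}

Several other ingredients have a history. Constraints on individual flux surfaces go back to Kruskal and Kulsrud \cite{KK}, and the role of singular Casimirs at neutral lines was stressed by Yoshida and Dewar \cite{YD}. Many Casimirs were used at once to sharpen the energy-Casimir method by Lin \cite{Lin} for plane flows and by Lemou, M\'ehats and Rapha\"el \cite{LMR} for galaxies. The truncation in Section \ref{sec:ideal} is Lebesgue's \cite{Leb}, and topological constraints on $H^1$ flux functions were used to construct equilibria in \cite{LS}. The last section contains examples and lists what we do not prove.

\section{The equations of 2D magnetohydrodynamics}

\subsection{Equilibria and the energy principle}

Let $M$ be a compact connected domain with smooth boundary in the plane or in a flat cylinder $(\R/\ell\Z)\times\R$. The walls are perfectly conducting: $\psi$ equals a time-independent constant on each boundary component. The velocity is tangent to $\partial M$, and vanishes there if $\nu>0$.

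An \emph{equilibrium} is a function $\bp\in C^\infty(M)$, constant on each boundary component, such that
$$J\,\nabla\bp=\nabla p,\qquad J:=-\Delta\bp,$$
for a smooth function $p$, the pressure. Then $(0,\bp)$ solves \eqref{mhd} with $\eta=0$. Both $p$ and $J$ are constant along the field lines. Outside the critical set of $\bp$ we define $J'$ by $\nabla J=J'\,\nabla\bp$. By a \emph{level} we mean a connected component of a level set of $\bp$.

\begin{definition}\label{def:simple}
An equilibrium is \emph{simple} if:
\begin{enumerate}
\item[i)] $\nabla\bp\neq0$ on $\partial M$;
\item[ii)] the critical set of $\bp$ consists of finitely many nondegenerate points and finitely many embedded circles, called \emph{neutral circles}, along which the Hessian has rank one;
\item[iii)] no level contains two saddles.
\end{enumerate}
\end{definition}

Displacing $\bp$ along the divergence-free field with stream function $\chi$ changes it, to first order and up to sign, by
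\begin{equation}\label{idealvar}
w=\bar B\cdot\nabla\chi,\qquad\chi\in C_c^\infty(\operatorname{int}M).
\end{equation}
We call such $w$ an \emph{ideal variation}. The second derivative of the magnetic energy $\frac12\int|\nabla\psi|^2$ along this displacement is
$$\delta W(w)=\int_M|\nabla w|^2-J'w^2 .$$

\begin{definition}\label{def:stable}
An equilibrium is \emph{strictly stable} if there is $\gamma\in(0,1]$ such that $\delta W(w)\ge\gamma\int|\nabla w|^2$ for all ideal variations $w$.
\end{definition}

In Sections 2--4 we fix a simple equilibrium $\bp$. We write $f\lesssim g$ for $f\le Cg$, where $C$ depends only on $M$, $\bp$, and on exponents and auxiliary functions fixed in advance.

\subsection{Solutions and the energy inequality}

Let $\V$ be the space of $H^1$ functions that are constant on each boundary component and vanish on a chosen one. The norm $\|v\|:=\|\nabla v\|_{L^2}$ on $\V$ is equivalent to the $H^1$ norm. After adding a constant to $\psi$ we have $\psi=\bp+v$ with $v\in\V$, and $d^2=\|u\|_{L^2}^2+\|v\|^2$.

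We say that $(u,\psi)$ \emph{solves the induction equation} on $[0,T]$ if the following holds. The field $u$ is divergence-free and tangent to $\partial M$. The curves $u(t)$ and $v(t)$ are weakly continuous in $L^2$ and $\V$. The boundary values of $v$ do not depend on $t$, and $\Delta\psi\in L^2([0,T]\times M)$ if $\eta>0$. Finally, the second equation of \eqref{mhd} holds in the sense of distributions.

Such a pair is a \emph{finite-energy solution} if, in addition, for all $t$
\begin{equation}\label{energy}
\|u(t)\|^2_{L^2}+\|\nabla\psi(t)\|^2_{L^2}+2\eta\int_0^t\|\Delta\psi\|^2_{L^2}\le\|u(0)\|^2_{L^2}+\|\nabla\psi(0)\|^2_{L^2}.
\end{equation}
This class contains the smooth and the Leray--Hopf solutions of \eqref{mhd}. The first equation of \eqref{mhd} will be used only through \eqref{energy}.

We have $\int\nabla\bp\cdot\nabla v=\int Jv+\int_{\partial M}v\,\partial_n\bp$, and the last term is constant in time. Hence \eqref{energy} is equivalent to
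\begin{equation}\label{relenergy}
d(t)^2+2\eta\int_0^t\|\Delta\psi\|^2_{L^2}\le D(t)^2,\qquad D(t)^2:=D_0^2+2\int_MJ\,\big(v(0)-v(t)\big),
\end{equation}
with $D_0=d(0)$. Note that $D$ is a continuous function of $t$.

Throughout the paper $\eps$ is a small parameter, and
$$\delta:=\eps^{9/10},\qquad Z(v):=\{|v|\ge\delta/2\}.$$
Trudinger's inequality \cite{Tru} states that $\int_M\exp(c\,v^2/\|v\|^2)\lesssim1$ for some $c>0$. So there is $a_0>0$ such that
\begin{equation}\label{trudinger}
|Z(v)|\lesssim\exp(-a_0\eps^{-1/5})\qquad\text{whenever }\|v\|\le\eps.
\end{equation}
In particular, $\int_{Z(v)}(1+v^4)$ is smaller than any power of $\eps$. We also need an elementary bound on lines.

\begin{lemma}\label{lem:lines}
Let $v\in\V$ be Lipschitz, let $x_i$ be either of the two coordinates, and let $v^*(h)$ be the supremum of $|v|$ over $M\cap\{x_i=h\}$. Then $\int v^*(h)^k\,dh\lesssim\|v\|^k$ for every $k\ge2$.
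\end{lemma}

\begin{proof}
Extend $v$ to a compactly supported Lipschitz function with comparable $H^1$ norm. On each line or circle $\{x_i=h\}$ we have $\sup|v|^k\lesssim\int|v|^k+|v|^{k-1}|\nabla v|$. Now integrate in $h$, and use the Cauchy--Schwarz inequality and the embedding $H^1\subset L^{2k-2}$.
\end{proof}

\section{Casimirs near an equilibrium}

\subsection{The Reeb graph and profiles}

The levels of $\bp$ form a finite graph $\Gamma$, the Reeb graph. Its vertices are the extremum points, the figure-eight levels of the saddles, the neutral circles, and the boundary components.

An open edge $e$ corresponds to an open annulus $M_e\subset M$, filled by closed field lines on which $\bp$ runs through an interval $I_e$. Every such field line separates $M$, so $M\setminus M_e$ has two components, one at each end of $I_e$. We write $d\tau=dl/|\nabla\bp|$ for the time along field lines. With $s=\bp$, the area element on $M_e$ is $ds\,d\tau$.

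For a vertex $a$ let $m_a$ be the value of $\bp$ at $a$, and let $U_a$ be the component of $\{|\bp-m_a|<r_0\}$ containing its level. Here $r_0$ is fixed and so small that the sets $U_a$ are disjoint.

If $a$ is a neutral circle, the Morse--Bott lemma gives coordinates $(\theta,y)$ near the closure of $U_a$, with $\theta\in S^1$, in which $\bp=m_a\mp y^2$. The area element is $\alpha\,d\theta\,dy$ with a smooth $\alpha>0$. For $v\in\V$ the traces satisfy
\begin{equation}\label{trace}
\|v(\cdot,y)\|_{L^3}\lesssim\|v\|,\qquad\|v(\cdot,y)-v(\cdot,y')\|_{L^2}\lesssim|y-y'|^{1/2}\|v\| .
\end{equation}

\begin{definition}
A \emph{profile} is a function $Q(x,s)$ on the tube $\{(x,s)\in M\times\R:|s-\bp(x)|<\delta\}$ that is locally independent of $x$, of class $C^1$ in $s$, and bounded together with $\partial_sQ$. Fix a smooth $\zeta\colon\R\to[0,1]$ supported in $(-1,1)$ and equal to $1$ on $[-\frac12,\frac12]$. The \emph{Casimir} of $Q$ is
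$$\Cas_Q(\psi)=\int_M\tilde Q(x,\psi(x))\,dx,\qquad\tilde Q(x,s):=Q(x,s)\,\zeta\Big(\frac{s-\bp(x)}\delta\Big).$$
\end{definition}

We use three kinds of profiles, each defined for all small $\delta$.
\begin{enumerate}
\item[i)] A \emph{vertex profile} is $F(s)\one_{U_a}(x)$, where $F$ is smooth and supported in $|s-m_a|<r_0/2$.
\item[ii)] An \emph{edge profile} is given by a smooth function $q$ whose derivative is supported in $I_e$, at distance more than $\delta$ from its ends. It equals $q(s)$ for $x\in M_e$. On each component of $M\setminus M_e$ it is constant, equal to the value of $q$ at the corresponding end of $I_e$.
\item[iii)] The \emph{barrier} of a neutral circle $a$ with $\bp=m_a\mp y^2$ is $R_a=\big(\pm(s-m_a)\big)_+^4\,\one_{U_a}(x)$.
\end{enumerate}
The Casimirs of edge profiles are a localized form of the edgewise invariants of \cite{IK}. They make sense for all $\psi$ near $\bp$, whatever the Reeb graph of $\psi$ may be.

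\begin{lemma}\label{lem:balance}
If $(u,\psi)$ solves the induction equation, then
$$\frac d{dt}\,\Cas_Q(\psi)=\int_Mu\cdot(\nabla_x\tilde Q)(x,\psi)+\eta\int_M(\partial_s\tilde Q)(x,\psi)\,\Delta\psi .$$
The first integrand vanishes outside $Z(v)$ and is bounded by $C\delta^{-1}|u|\sup|Q|$.
\end{lemma}

\begin{proof}
Since $\partial_t\psi$ and $\nabla\psi$ are integrable, the chain rule applies. The identity follows from $\int u\cdot\nabla\big[\tilde Q(x,\psi(x))\big]=0$. As $Q$ is locally independent of $x$, we have $\nabla_x\tilde Q=-\delta^{-1}Q\,\zeta'\,\nabla\bp$.
\end{proof}

\subsection{The pressure as a Casimir}

The pressure is a function on $\Gamma$, but its branches need not agree near a vertex. We approximate it by profiles.

\begin{proposition}\label{prop:pressure}
The function $J'$ is bounded, except near the neutral circles, where $|J'|\lesssim1/|y|$. For small $\delta$ there are profiles $P^\delta$, with $P^\delta$ and $\partial_sP^\delta$ bounded uniformly in $\delta$, that have the following properties. Put $K_\delta(x)=\partial_s^2P^\delta(x,\bp(x))$.
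\begin{enumerate}
\item[i)] Uniformly in $v\in\V$ with $\|v\|\le\eps$,
$$N(v):=\Cas_{P^\delta}(\bp+v)-\Cas_{P^\delta}(\bp)-\int_MJv=\frac12\int_MK_\delta v^2+o(\eps^2).$$
\item[ii)] $\big|\int K_\delta v^2\big|\lesssim\|v\|^2$ for all $v\in\V$.
\item[iii)] If $\delta_n\to0$, $w_n\to w$ weakly in $\V$, and $w$ vanishes on the neutral circles, then $\int K_{\delta_n}w_n^2\to\int J'w^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
On $M_e$ we have $p=p_e(\bp)$, $J=p_e'(\bp)$ and $J'=p_e''(\bp)$. For each vertex $a$ we first choose a smooth function $F_a$ that approximates $p_e$ near $m_a$ for all adjacent edges $e$.

If $a$ is a boundary component, then $p_e$ is smooth up to $m_a$, and we let $F_a$ extend it.

Let $a$ correspond to a critical point, and let $r$ be the distance to that point. There is a polynomial $F_a$ with $p-F_a(\bp)=O(r^8)$. Indeed, for any polynomial $F$ the lowest term in the Taylor series of $p-F(\bp)$ Poisson commutes with the quadratic part of $\bp$. It is therefore a multiple of a power of that quadratic form, and it can be removed by changing $F$. Now apply $k$ times the vector field
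$$Y=\nabla\bp/|\nabla\bp|^2,$$
which acts as $d/ds$ on functions of $\bp$ and lowers the order of vanishing by at most two. A field line of an adjacent edge with $\bp=s$ contains a point with $r\asymp|s-m_a|^{1/2}$. Hence
\begin{equation}\label{morsevertex}
|(p_e-F_a)^{(k)}(s)|\lesssim|s-m_a|^{4-k},\qquad 0\le k\le3.
\end{equation}

Let $a$ be a neutral circle. Then $p$ is a smooth function of $y$ whose derivative vanishes at $y=0$. Its even part is a smooth function of $y^2$, which we write as $F_a(\bp)$. Its odd part is $O(y^3)$. So the functions $p_e-F_a$ for the two adjacent edges are opposite to each other, and
\begin{equation}\label{neutralvertex}
|(p_e-F_a)^{(k)}(s)|\lesssim|s-m_a|^{3/2-k},\qquad 0\le k\le3.
\end{equation}
The cases $k=2$ of \eqref{morsevertex} and \eqref{neutralvertex} give the statement about $J'$.

Cut off each $F_a$ so that it is supported in $|s-m_a|<r_0/2$ and is unchanged near $m_a$. For an edge $e$ with ends $a,b$ put $g_e=p_e-F_a-F_b$ on $I_e$. Fix a smooth function $\vartheta$ that vanishes on $(-\infty,2]$ and equals $1$ on $[3,\infty)$, and define
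$$P^\delta(x,s)=\sum_aF_a(s)\one_{U_a}(x)+\sum_eg_e(s)\,\vartheta\Big(\frac{\operatorname{dist}(s,\R\setminus I_e)}\delta\Big)\one_{M_e}(x).$$
This is a sum of vertex and edge profiles, and it is bounded together with $\partial_sP^\delta$ uniformly in $\delta$. Put $j_\delta=\partial_sP^\delta(x,\bp(x))-J$. By \eqref{morsevertex}, away from the neutral circles
$$|j_\delta|\lesssim\delta^3,\qquad|K_\delta-J'|\lesssim\delta^2,\qquad|\partial_s^3P^\delta|\lesssim1 .$$
Near a neutral circle \eqref{neutralvertex} gives three facts.
\begin{itemize}
\item $j_\delta$ is an odd function of $y$, of size $O(\delta^{1/2})$, supported in $y^2\le3\delta$.
\item $K_\delta=F_a''(\bp)+k_\delta(y)$, where $k_\delta$ is odd and $|k_\delta|\lesssim1/|y|$. Also $|K_\delta|\lesssim\delta^{-1/2}$, and $K_\delta=J'$ for $y^2>3\delta$.
\item $|\partial_s^3P^\delta(x,s)|\lesssim(|y|+\delta^{1/2})^{-3}$ on the tube.
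\end{itemize}

To prove i), apply Taylor's formula in $s$ outside $Z(v)$. The contribution of $Z(v)$ is $o(\eps^2)$ by \eqref{trudinger}. Since $j_\delta$ is odd near the neutral circles, \eqref{trace} gives
$$\Big|\int j_\delta v\Big|\lesssim\delta^{1/2}\cdot\delta^{1/2}\cdot\delta^{1/4}\|v\|\le\eps^{17/8}.$$
Again by \eqref{trace}, the cubic remainder is $O(\delta^{-1}\|v\|^3)=O(\eps^{21/10})$. This proves i).

Finally, \eqref{trace} implies
$$\|(\alpha v^2)(\cdot,y)-(\alpha v^2)(\cdot,-y)\|_{L^1}\lesssim|y|^{1/2}\|v\|^2 .$$
As $k_\delta$ is odd, $\big|\int_{|y|<\lambda}k_\delta v^2\big|\lesssim\lambda^{1/2}\|v\|^2$ uniformly in $\delta$. This gives ii). For iii), note that $w_n\to w$ in $L^2$, that $K_{\delta_n}\to J'$ uniformly outside the strips $|y|<\lambda$, and that $\int_{|y|<\lambda}|J'|w^2\lesssim\lambda\|w\|^2$ by Hardy's inequality. It remains to let $\lambda\to0$.
\end{proof}

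\subsection{The closure of the space of ideal variations}

Let $X$ be the space of all $w\in H^1_0(M)$ that vanish on the neutral circles and satisfy $\oint w\,d\tau=0$ on every closed field line. It is closed and contains all ideal variations. The form $\delta W$ is continuous on $X$, by Proposition \ref{prop:pressure} and Hardy's inequality.

\begin{proposition}\label{prop:density}
Ideal variations are dense in $X$. In particular, if $\bp$ is strictly stable, then $\int J'w^2\le(1-\gamma)\|w\|^2$ for all $w\in X$.
\end{proposition}

\begin{proof}
Let $X_0$ be the closure of the space of ideal variations. It is also weakly closed. Suppose that an $H^1$ function has compact support in an annulus $M_e$ or in a flow box of $\bar B$, and has zero integral along each field line there. Then it lies in $X_0$: mollify it in coordinates that straighten $\bar B$, and integrate along the field lines to obtain $\chi$.

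Take $w\in X$ with $\|w\|=1$. For a vertex $a$ and small $\rho>0$ put
$$g_a=\zeta\big((\bp-m_a)/\rho^2\big)\one_{U_a}.$$
By the previous paragraph, $w-\sum_ag_aw\in X_0$. So it suffices to show that each $g_aw$ is congruent modulo $X_0$ to a function that tends weakly to zero as $\rho\to0$.

Suppose that $a$ is not a saddle, and let $r$ be the distance to its level. Then $w/r$ is square integrable near that level. For a boundary component or a neutral circle this is Hardy's inequality. For an extremum it follows from the Poincar\'e inequality on the small closed field lines, on which $w$ has zero mean. Since $|\nabla g_a|\lesssim1/r$, we get $g_aw\to0$ in $H^1$.

Now let $a$ be a saddle, let $r$ be the distance to the saddle point, and assume $m_a=0$. Choose Morse coordinates in which $\bp=z_1z_2$ and the $z_1$-axis is the outgoing direction of $\bar B$. Let $N_\rho=\{|z_1|,|z_2|\le\rho\}$. The set $\{|\bp|<\rho^2\}\cap U_a\setminus N_\rho$ consists of two flow boxes $S_1,S_2$, running along the two loops of the figure eight.

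Let $\sigma$ be a cutoff that vanishes on $N_{2\rho}$, equals $1$ outside $N_{3\rho}$, and has $|\nabla\sigma|\lesssim1/\rho$. For $|s|<\rho^2$ put
$$A_i(s)=\int_{S_i\cap\{\bp=s\}}\sigma w\,d\tau .$$
Fix a smooth function $h$ whose derivative is supported in $(1,2)$ and has integral $1$. Let $\beta_i=\bar B\cdot\nabla\big[h(|z_1|/\rho)\big]$ on the initial part $\rho<|z_1|<2\rho$ of $S_i$, and let $\beta_i=0$ elsewhere. Then $\beta_i$ has integral $1$ along each field line of $S_i$, and $|\beta_i|+\rho|\nabla\beta_i|\lesssim1$ on $S_i$. Therefore $g_aw$ is congruent modulo $X_0$ to
$$w_\rho=g_a\Big((1-\sigma)w+\sum_iA_i(\bp)\beta_i\Big).$$
This function is supported in $N_{3\rho}$. It tends weakly to zero provided that it stays bounded in $H^1$.

Let $\bar w$ be the mean of $w$ over $N_{3\rho}$. By the Poincar\'e inequality,
\begin{equation}\label{wrho}
\|w_\rho\|^2\lesssim1+\bar w^2+\sum_i\Big(\sup A_i^2+\rho^2\int|A_i'|^2ds\Big).
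\end{equation}
Integration by parts gives $A_i'(s)=\int\operatorname{div}(\sigma wY)\,d\tau$, where $|Y|\lesssim r^{-1}$ and $|\operatorname{div}Y|\lesssim r^{-2}$. A field line of $S_i$ spends a bounded time in each shell $r\asymp2^k\rho$, $k\ge0$, so $\int r^{-2}d\tau\lesssim\rho^{-2}$ along it. The Cauchy--Schwarz inequality yields
$$\rho^2\int|A_i'|^2ds\lesssim\int_{S_i}|\nabla w|^2+\frac{w^2}{r^2}.$$
The part of $S_i$ in the $k$-th shell has area $O(\rho^2)$. By the Sobolev--Poincar\'e inequality, the $L^4$ norm of $w$ on that shell is $O\big((2^k\rho)^{1/2}(|\bar w|+k+1)\big)$. So the shell contributes $O\big(2^{-k}(|\bar w|+k+1)^2\big)$ to $\int_{S_i}w^2/r^2$, and
\begin{equation}\label{Aprime}
\rho^2\int|A_i'|^2ds\lesssim1+\bar w^2 .
\end{equation}

On one side of the figure eight, say for $s>0$, the level set of $\bp$ in $U_a$ consists of two closed field lines. The $i$-th one passes once through $S_i$ and closes up inside $N_\rho$. As $w\in X$, on this field line
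$$A_i(s)+\bar w\,T_i(s)=-\oint(1-\sigma)(w-\bar w)\,d\tau,\qquad T_i(s):=\oint(1-\sigma)\,d\tau\asymp1+\log\frac{\rho^2}s .$$
Fix $\kappa\in(0,\frac12]$. We have $\int_{N_{3\rho}}(w-\bar w)^2\lesssim\rho^2$. Averaging over $s$, we find $s\in(\kappa\rho^2,2\kappa\rho^2)$ with
\begin{equation}\label{Avalue}
|A_i(s)+\bar w\,T_i(s)|\le C_\kappa,
\end{equation}
where $C_\kappa$ does not depend on $\rho$.

Taking $\kappa=\frac12$ and using \eqref{Aprime}, we get $\sup|A_i|\lesssim1+|\bar w|$. For general $\kappa$, \eqref{Avalue} now gives
$$|\bar w|\log\frac1{2\kappa}\le C(1+|\bar w|)+C_\kappa',$$
with $C$ independent of $\kappa$ and $\rho$. Fixing a small $\kappa$, we see that $\bar w$ is bounded uniformly in $\rho$. Hence so is the right-hand side of \eqref{wrho}.
\end{proof}

\section{Nonlinear stability}

In this section $\bp$ is simple and strictly stable.

\subsection{The energy-Casimir estimate}

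We first show that finitely many Casimirs enforce the constraints of the energy principle accurately enough.

\begin{lemma}\label{lem:coercive}
There are edge profiles $Q_1,\dots,Q_n$ and numbers $c_0,\eps_0>0$ with the following property. Suppose that $\eps<\eps_0$, that $v\in\V$ has $\|v\|\le\eps$, and that
\begin{equation}\label{constraints}
\max_{\partial M}|v|\le c_0\eps,\qquad|\Cas_{Q_i}(\bp+v)-\Cas_{Q_i}(\bp)|\le c_0\eps,\qquad\Cas_{R_a}(\bp+v)\le c_0\eps^{9/2}
\end{equation}
for all $i$ and all neutral circles $a$. Then $\int K_\delta v^2\le(1-\gamma/2)\eps^2$.
\end{lemma}

\begin{proof}
For each edge $e$ and each compact interval in $I_e$ with distinct rational endpoints, choose an edge profile for which $q'$ is non-negative, nonzero and supported in that interval. Enumerate these profiles as $Q_1,Q_2,\dots$

If the lemma is false, there are $\eps_n\to0$ and $v_n$ with $\|v_n\|\le\eps_n$ that satisfy \eqref{constraints} for $i\le n$ with $c_0=1/n$, but violate the conclusion. Passing to a subsequence, we may assume that $w_n=v_n/\eps_n$ converges weakly to some $w\in H^1_0$ with $\|w\|\le1$. We claim that $w\in X$.

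For fixed $i$, Taylor's formula and \eqref{trudinger} give
$$\Cas_{Q_i}(\bp+v_n)-\Cas_{Q_i}(\bp)=\eps_n\int_{M_e}q_i'(\bp)\,w_n+O(\eps_n^2).$$
Hence $\int q_i'(s)\big(\oint w\,d\tau\big)ds=0$. The inner integral is continuous in $s\in I_e$, and it has a zero in every subinterval. So it vanishes identically.

Let $a$ be a neutral circle, say with $\bp=m_a-y^2$. Outside $Z(v_n)$ the integrand of $\Cas_{R_a}(\bp+v_n)$ is $(v_n-y^2)_+^4$. Substituting $y=\eps_n^{1/2}z$, we obtain from \eqref{constraints} and \eqref{trudinger} that
$$\int_{-1}^1\int_{S^1}\big(w_n(\theta,\eps_n^{1/2}z)-z^2\big)_+^4\,d\theta\,dz\to0 .$$
By \eqref{trace} and the compactness of the trace, $w_n(\theta,\eps_n^{1/2}z)\to w(\theta,0)$ in $L^2(d\theta\,dz)$. Fatou's lemma then shows that $w(\theta,0)\le0$. On the other hand, the condition $\oint w\,d\tau=0$ says that $\int\alpha w\,d\theta=0$ for $y\neq0$, and by continuity this holds for $y=0$ as well. Thus $w$ vanishes on the neutral circle, and the claim is proved.

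By Propositions \ref{prop:pressure} and \ref{prop:density},
$$\int K_{\delta_n}w_n^2\to\int J'w^2\le1-\gamma,$$
which contradicts the choice of $v_n$.
\end{proof}

\begin{proposition}\label{prop:main}
There are $c_1\in(0,1)$ and $\eps_1>0$ with the following property. Let $\eps<\eps_1$. Let $(u,\psi)$ solve the induction equation on $[0,T]$ and satisfy \eqref{relenergy} for some $D_0\le c_1\eps$. Assume that $\eta T\le c_1\eps^2$ and that one of the following holds:
\begin{enumerate}
\item[a)] $T\le\exp(c_1\eps^{-1/5})$;
\item[b)] $\sup_M|v(t)|<\delta/2$ at every time $t$ at which $\|v(t)\|\le\eps$.
\end{enumerate}
Then $D(t)<\eps$ for all $t\in[0,T]$.
\end{proposition}

\begin{proof}
Otherwise there is a first time $t_*$ with $D(t_*)=\eps$. By \eqref{relenergy}, on $[0,t_*]$ we have $d\le\eps$ and $\eta\int_0^{t_*}\|\Delta\psi\|^2_{L^2}\le\eps^2$. Below, the implicit constants do not depend on $c_1$.

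Let $Q$ be one of the profiles $P^\delta$, $Q_i$, $R_a$, and integrate the identity of Lemma \ref{lem:balance} over $[0,t_*]$. In case b) the first term vanishes. In case a) it contributes at most $CT\delta^{-1}\eps\exp(-\frac12a_0\eps^{-1/5})$ by \eqref{trudinger}, which is $o(\eps^5)$ if $c_1<a_0/4$. The second term contributes at most
$$(\eta t_*)^{1/2}\,\eps\,\sup_t\|\partial_s\tilde Q(\cdot,\psi(t))\|_{L^2}.$$
The supremum is $O(1)$ for $P^\delta$ and $Q_i$, since the term containing $\delta^{-1}\zeta'$ is supported in $Z(v)$. It is $O(\eps^3)$ for $R_a$, since $(\pm(\psi-m_a))_+\le|v|$ on $U_a$. So between the times $0$ and $t_*$ the Casimirs change by
\begin{equation}\label{drift}
O(\sqrt{c_1}\,\eps^2)+o(\eps^2)\quad\text{for }P^\delta\text{ and }Q_i,\qquad O(\eps^5)\quad\text{for }R_a.
\end{equation}

At time $0$ we have $\|v(0)\|\le c_1\eps$. So the boundary values of $v$ are $O(c_1\eps)$, and
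$$\Cas_{Q_i}(\psi(0))-\Cas_{Q_i}(\bp)=O(c_1\eps)+o(\eps).$$
For a neutral circle put $v^*(\theta)=\sup_y|v(0)(\theta,y)|$. The proof of Lemma \ref{lem:lines}, applied in the coordinates $(\theta,y)$, gives
$$\Cas_{R_a}(\psi(0))\lesssim\iint(v^*-y^2)_+^4\,dy\,d\theta\lesssim\int(v^*)^{9/2}d\theta\lesssim(c_1\eps)^{9/2}.$$
Together with \eqref{drift}, this shows that $v(t_*)$ satisfies \eqref{constraints}, provided that $c_1$ and then $\eps_1$ are chosen small enough.

By the definitions of $D$ and $N$,
$$D(t_*)^2=D_0^2+2N(v(t_*))-2N(v(0))-2\big[\Cas_{P^\delta}(\psi(t_*))-\Cas_{P^\delta}(\psi(0))\big].$$
Proposition \ref{prop:pressure} and Lemma \ref{lem:coercive} give $2N(v(t_*))\le(1-\gamma/2)\eps^2+o(\eps^2)$ and $N(v(0))=O(c_1^2\eps^2)+o(\eps^2)$. Using \eqref{drift} for the last term, we arrive at
$$\eps^2\le(1-\gamma/2)\eps^2+C\sqrt{c_1}\,\eps^2+o(\eps^2).$$
This is false for small $c_1$ and $\eps$.
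\end{proof}

\subsection{Weak and resistive solutions}

Case a) of Proposition \ref{prop:main} with $D_0=d(0)$ gives the following statement, which uses no conservation of topology.

\begin{theorem}\label{thm:weak}
Let $\nu,\eta\ge0$ and $\eps<\eps_1$. Every finite-energy solution with $d(0)\le c_1\eps$ satisfies
$$d(t)<\eps\qquad\text{for}\qquad t\le\min\big\{c_1\eps^2/\eta,\ \exp(c_1\eps^{-1/5})\big\}.$$
\end{theorem}

\begin{corollary}\label{cor:res}
There are $c,C>0$ such that, for all small $\eta>0$ and all $\nu\ge0$, every finite-energy solution satisfies $d(t)\le C(d(0)+\sqrt{\eta t})$ as long as $d(0)+\sqrt{\eta t}\le c\,|\log\eta|^{-5}$.
\end{corollary}

\begin{proof}
For $t>0$ take $\eps=(d(0)+\sqrt{\eta t})/c_1$ and $c=c_1^6$. Then $d(0)\le c_1\eps$ and $\eta t\le c_1\eps^2$. Moreover, $\eps\le(c_1/|\log\eta|)^5$, so $\exp(c_1\eps^{-1/5})\ge1/\eta\ge t$. Hence Theorem \ref{thm:weak} applies.
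\end{proof}

\subsection{Smooth solutions without resistivity}\label{sec:ideal}

To reach all times we must verify condition b). The $H^1$ norm does not control the supremum in two dimensions. It does so, however, for functions obtained by an area-preserving map from a function uniformly close to $\bp$.

\begin{lemma}\label{lem:sup}
Let $\psi_0$ be Lipschitz with $\sup|\psi_0-\bp|\lesssim\eps^{19/20}$, and let $\Phi$ be an area-preserving diffeomorphism of $M$. If $v=\psi_0\circ\Phi^{-1}-\bp$ lies in $\V$ and $\|v\|\le\eps$, then $\sup|v|\lesssim\eps^{19/20}$, with a constant independent of $\Phi$.
\end{lemma}

\begin{proof}
Fix $x\in M$. The point $\Phi^{-1}(x)$ lies in a path-connected set $W\subset M$ of diameter $O(\eps)$ and area at least $c\eps^2$. On $W$ the function $\psi_0$ varies by $O(\eps^{19/20})$.

The set $\Phi(W)$ has the same area, so it is not contained in the disk of radius $c'\eps$ about $x$, for a small constant $c'$. It therefore contains a path that starts at $x$, stays in this disk and ends on its boundary. Along this path both $\psi_0\circ\Phi^{-1}$ and $\bp$ vary by $O(\eps^{19/20})$. So on the path
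$$|v|\ge\mu:=|v(x)|-C\eps^{19/20}.$$
The projection of the path to one of the coordinate axes has length at least $c'\eps/2$. If $\mu>0$, Lemma \ref{lem:lines} with $k=20$ gives $\mu^{20}\eps\lesssim\eps^{20}$, that is, $\mu\lesssim\eps^{19/20}$.
\end{proof}

An initial perturbation of small energy need not be uniformly small, since it may contain tiny islands with large flux. They are branches of small area in the Reeb graph of $\psi(0)$, and we cut them off.

\begin{lemma}\label{lem:prune}
Let $\psi_0=\bp+v_0$ be smooth, with $v_0\in\V$ and $\|v_0\|\le\eps$, where $\eps$ is small. There are an open set $U\subset\operatorname{int}M$ with $|U|\lesssim\eps^3$ and a Lipschitz function $\hat\psi_0$ that equals $\psi_0$ outside $U$, is locally constant on $U$, and satisfies $\sup|\hat\psi_0-\bp|\lesssim\eps^{19/20}$.
\end{lemma}

\begin{proof}
Put $\kappa=\eps^{19/20}$. By Lemma \ref{lem:lines} with $k=60$, for each coordinate the set of $h$ with $v_0^*(h)>\kappa$ has measure $O(\eps^3)$. So there is a rectangular grid of mesh $O(\eps)$ on whose lines $|v_0|\le\kappa$. The same bound holds on $\partial M$, where $|v_0|\lesssim\eps$.

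For a cell $E$ of the grid let $[h_-,h_+]$ be the smallest interval containing $\bp(E\cap M)$. Its length is $O(\eps)$. On $E\cap M$ define $\hat\psi_0$ by truncating $\psi_0$ to the interval $[h_--2\kappa,\,h_++2\kappa]$. This changes nothing near the grid or near $\partial M$, so $\hat\psi_0$ is Lipschitz. The set $U=\{\hat\psi_0\neq\psi_0\}$ is open, and $\hat\psi_0$ is locally constant on it. Finally, $U\subset\{|v_0|>\kappa\}$, so $|U|\lesssim\eps^3$.
\end{proof}

\begin{theorem}\label{thm:ideal}
Let $\bp$ be a simple strictly stable equilibrium. There are $c,C>0$ such that every smooth solution of \eqref{mhd} with $\eta=0$, $\nu\ge0$ and $d(0)\le c$ satisfies $d(t)\le C\,d(0)$ on its whole interval of existence.
\end{theorem}

\begin{proof}
Let $\eps$ be any small positive number with $\eps\ge4d(0)/c_1$, and let $\Phi_t$ be the flow of $u$. Then $\psi(t)=\psi(0)\circ\Phi_t^{-1}$. Apply Lemma \ref{lem:prune} to $\psi(0)$ and put
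$$\hat\psi(t)=\hat\psi_0\circ\Phi_t^{-1},\qquad\hat v=\hat\psi-\bp,\qquad f=\psi-\hat\psi .$$
The pair $(u,\hat\psi)$ solves the induction equation, and $\hat\psi$ has the same boundary values as $\psi$. We have $\nabla\hat\psi=0$ on $\Phi_t(U)$, and $\nabla f=0$ almost everywhere outside $\Phi_t(U)$. Hence at all times
$$\|\nabla\psi\|_{L^2}^2=\|\nabla\hat\psi\|_{L^2}^2+\|f\|^2 .$$
The energy inequality \eqref{energy} therefore reads
\begin{equation}\label{pruned}
\|u(t)\|_{L^2}^2+\|\hat v(t)\|^2+\|f(t)\|^2\le D(t)^2:=D_0^2+2\int_MJ\,\big(\hat v(0)-\hat v(t)\big),
\end{equation}
where $D_0^2$ is the value of the left-hand side at $t=0$. In particular, $(u,\hat\psi)$ satisfies \eqref{relenergy}.

Since $|U|\lesssim\eps^3$, both $\|\hat v(0)\|$ and $\|f(0)\|$ are at most $\|v(0)\|+O(\eps^{3/2})$. So $D_0\le2d(0)+O(\eps^{3/2})\le c_1\eps$. By Lemma \ref{lem:sup}, whenever $\|\hat v(t)\|\le\eps$ we have $\sup|\hat v(t)|\lesssim\eps^{19/20}$, which is less than $\delta/2$ for small $\eps$.

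Thus case b) of Proposition \ref{prop:main} applies to $(u,\hat\psi)$ on every compact interval of existence, and $D(t)<\eps$. As $v=\hat v+f$, inequality \eqref{pruned} gives $d(t)\le2\eps$. Letting $\eps$ decrease to $4d(0)/c_1$, we obtain the theorem with $C=8/c_1$.
\end{proof}

\begin{remark}
Only the induction equation and the inequality \eqref{energy} were used. So Theorem \ref{thm:ideal} holds for any model in which a smooth incompressible flow transports $\psi$ and the total energy does not increase.
\end{remark}

\section{Examples and open questions}

\subsection{Current sheets and doublets}

\begin{example}\label{ex:shear}
Let $M=(\R/\ell\Z)\times[-L,L]$ and $\bp=\bp(x_2)$. Suppose that $b=\bp'$ has only simple zeros and $b(\pm L)\neq0$. This is a simple equilibrium with $J'=-b''/b$. An ideal variation has the form $w=b\,\xi$, where $\xi$ has zero mean in $x_1$ and vanishes near the walls. Integration by parts gives the classical identity
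$$\delta W(w)=\int_Mb^2|\nabla\xi|^2 .$$
The Poincar\'e inequality in $x_1$ bounds $\int b^2\xi^2$ by a multiple of $\delta W(w)$. Next, Hardy's inequality $\int f^2\le4\int y^2f'^2$, applied to a cutoff of $\xi$ near each zero of $b$, bounds $\int\xi^2$ in the same way. Hence $\|w\|^2\lesssim\delta W(w)$. So \emph{every such field is strictly stable}, and Theorems A and B apply to it with no further assumption.

For the Harris sheet $b=\tanh x_2$ we have $J'=2/\cosh^2x_2$. In a long and wide channel $\delta W$ is indefinite on $H^1_0$, so the classical energy-Casimir criterion fails, and linear theory predicts tearing \cite{FKR}. By Corollary \ref{cor:res}, a perturbation of size at most $\frac c2|\log\eta|^{-5}$ nevertheless remains $O(|\log\eta|^{-5})$ up to a time of order $\eta^{-1}|\log\eta|^{-10}$.

The power of $\eta$ cannot be improved. Indeed, with $u=0$ and $\psi=\psi(t,x_2)$ the system \eqref{mhd} reduces to the heat equation, which changes the field by order one in time $1/\eta$.
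\end{example}

\begin{example}
Here is an equilibrium of the kind described in Example \ref{ex:intro}. For small $k>0$ put
$$\psi_0=kx_1^2-(k+\tfrac12)x_2^2-(x_1^4-6x_1^2x_2^2+x_2^4),\qquad\text{so that}\quad-\Delta\psi_0=1 .$$
In the variables $y_1=x_1/\sqrt k$, $y_2=x_2/k$ the function $\psi_0/k^2$ converges smoothly to $y_1^2-y_1^4-y_2^2/2$ as $k\to0$. So on the component $M$ of $\{\psi_0\ge-k^2\}$ containing the origin, $\psi_0$ is a simple equilibrium with two maxima and one saddle.

Let $Q$ be a nonconstant edge profile of the right island. For small $\lambda\neq0$ the implicit function theorem gives a smooth solution $\bp$, close to $\psi_0$ in $C^2$, of
$$-\Delta\bp=1+\lambda\,\partial_sQ(x,\bp),\qquad\bp|_{\partial M}=-k^2 .$$
It is a simple equilibrium with pressure $\bp+\lambda Q(x,\bp)$. It is strictly stable because $J'=O(\lambda)$. Its current differs on the two islands at equal values of $\bp$, so no Casimir $\int F(\psi)$ makes it a critical point. Steady states with such multivalued relations are studied by Elgindi and Huang \cite{EH}.
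\end{example}

\subsection{Open questions}

We have proved that the strict energy principle is sufficient for nonlinear stability. Its necessity is quoted above only for the linearized equations. We also say nothing about marginal equilibria, for which $\delta W$ is non-negative on $X$ and has a kernel, or about equilibria that are not simple.

\begin{problem}
Does a negative value of $\delta W$ always imply nonlinear instability in the energy norm? Which marginal equilibria are stable?
\end{problem}

Theorem \ref{thm:ideal} holds as long as the solution is smooth, while Theorem \ref{thm:weak} covers weak solutions only for an exponentially long time. The difference comes from the first term in Lemma \ref{lem:balance}. It accounts for small islands that detach, cross the field lines, and carry area from one edge of the Reeb graph to another.

\begin{problem}
Can such transport destabilize a strictly stable equilibrium in the class of weak solutions? Is the logarithm in Corollary \ref{cor:res} necessary?
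\end{problem}

Finally, the Reeb graph of the flux function is also conserved by axisymmetric and by compressible flows. It then carries further measures, the toroidal flux and the mass.

\begin{problem}
Extend Theorem \ref{thm:ideal} to axisymmetric perturbations of compressible tokamak equilibria with X-points.
\end{problem}

\begin{thebibliography}{99}
\addcontentsline{toc}{section}{References}

\bibitem{Arn} V.~I. Arnold, Conditions for nonlinear stability of stationary plane curvilinear flows of an ideal fluid, \emph{Dokl. Akad. Nauk SSSR} 162 (1965), 975--978.

\bibitem{BM} J.~M. Ball and J.~E. Marsden, Quasiconvexity at the boundary, positivity of the second variation and elastic stability, \emph{Arch. Rational Mech. Anal.} 86 (1984), 251--277.

\bibitem{BSS} C. Bardos, C. Sulem and P.-L. Sulem, Longtime dynamics of a conductive fluid in the presence of a strong magnetic field, \emph{Trans. Amer. Math. Soc.} 305 (1988), 175--191.

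\bibitem{BFV} R. Beekie, S. Friedlander and V. Vicol, On Moffatt's magnetic relaxation equations, \emph{Comm. Math. Phys.} 390 (2022), 1311--1339.

\bibitem{BFKK} I.~B. Bernstein, E.~A. Frieman, M.~D. Kruskal and R.~M. Kulsrud, An energy principle for hydromagnetic stability problems, \emph{Proc. Roy. Soc. London A} 244 (1958), 17--40.

\bibitem{EH} T.~M. Elgindi and Y. Huang, On the flexibility of 2D Euler steady states, arXiv:2604.12962.

\bibitem{FKR} H.~P. Furth, J. Killeen and M.~N. Rosenbluth, Finite-resistivity instabilities of a sheet pinch, \emph{Phys. Fluids} 6 (1963), 459--484.

\bibitem{HMRW} D.~D. Holm, J.~E. Marsden, T. Ratiu and A. Weinstein, Nonlinear stability of fluid and plasma equilibria, \emph{Phys. Rep.} 123 (1985), 1--116.

\bibitem{IK} A. Izosimov and B. Khesin, Classification of Casimirs in 2D hydrodynamics, \emph{Mosc. Math. J.} 17 (2017), 699--716.

\bibitem{IKM} A. Izosimov, B. Khesin and M. Mousavi, Coadjoint orbits of symplectic diffeomorphisms of surfaces and ideal hydrodynamics, \emph{Ann. Inst. Fourier} 66 (2016), 2385--2433.

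\bibitem{KK} M.~D. Kruskal and R.~M. Kulsrud, Equilibrium of a magnetically confined plasma in a toroid, \emph{Phys. Fluids} 1 (1958), 265--274.

\bibitem{LS} P. Laurence and E. Stredulinsky, Two-dimensional magnetohydrodynamic equilibria with prescribed topology, \emph{Comm. Pure Appl. Math.} 53 (2000), 1177--1200.

\bibitem{LMP} G. Laval, C. Mercier and R. Pellat, Necessity of the energy principles for magnetostatic stability, \emph{Nucl. Fusion} 5 (1965), 156--158.

\bibitem{Leb} H. Lebesgue, Sur le probl\`eme de Dirichlet, \emph{Rend. Circ. Mat. Palermo} 24 (1907), 371--402.

\bibitem{LMR} M. Lemou, F. M\'ehats and P. Rapha\"el, Orbital stability of spherical galactic models, \emph{Invent. Math.} 187 (2012), 145--194.

\bibitem{Lin} Z. Lin, Some stability and instability criteria for ideal plane flows, \emph{Comm. Math. Phys.} 246 (2004), 87--112.

\bibitem{PS} D. Pfirsch and R.~N. Sudan, Nonlinear ideal magnetohydrodynamics instabilities, \emph{Phys. Fluids B} 5 (1993), 2052--2061.

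\bibitem{Ruth} P.~H. Rutherford, Nonlinear growth of the tearing mode, \emph{Phys. Fluids} 16 (1973), 1903--1908.

\bibitem{Tru} N.~S. Trudinger, On imbeddings into Orlicz spaces and some applications, \emph{J. Math. Mech.} 17 (1967), 473--483.

\bibitem{VMI} V.~A. Vladimirov, H.~K. Moffatt and K.~I. Ilin, On general transformations and variational principles for the magnetohydrodynamics of ideal fluids. Part 2, \emph{J. Fluid Mech.} 329 (1996), 187--205.

\bibitem{Wael} F.~L. Waelbroeck, Current sheets and nonlinear growth of the $m=1$ kink-tearing mode, \emph{Phys. Fluids B} 1 (1989), 2372--2380.

\bibitem{YD} Z. Yoshida and R.~L. Dewar, Helical bifurcation and tearing mode in a plasma: a description based on Casimir foliation, \emph{J. Phys. A} 45 (2012), 365502.

\end{thebibliography}
\end{document}
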